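\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Kobayashi's conjecture on associated varieties]{Symplectic leaves of contractions and Kobayashi's conjecture on associated varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\VA}{\operatorname{V}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
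\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We study the restriction of a Harish-Chandra module $X$ over a reductive
Lie algebra $\g$ to a reductive subalgebra $\g'$. We prove that, if $X$ is
generated by a Harish-Chandra $\g'$-submodule $Y$, then the associated
variety of $Y$ is the image of the associated variety of $X$ under the
projection $\g^*\rightarrow\g'^*$. This settles a conjecture of Kobayashi
from 2011. The pair $(\g,\g')$ need not be symmetric, and neither
unitarity nor finiteness of multiplicities is assumed. We connect the two
varieties by a family of subvarieties in the dual of a contraction of $\g$.
We analyze these
subvarieties on slices to symplectic leaves, and find that the family is
constant. A minimal vector argument then shows that the image is closed.
\end{abstract}
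\maketitle

\section{Introduction}
\subsection{Harish-Chandra modules}
We work over $\C$. Let $\g$ be a reductive Lie algebra with an involution
$\theta$, and let $\g=\kf\oplus\p$ be the decomposition into the $1$- and
$(-1)$-eigenspaces. We write $Z(\g)$ for the center of $U(\g)$. By a
{\it Harish-Chandra} (shortly, HC) $\g$-module we mean a finitely generated
module on which $\kf$ and $Z(\g)$ act locally finitely. Such modules have
finite length. They include the underlying modules of the irreducible
admissible representations of real reductive groups.

A finitely generated $\g$-module $X$ has an {\it associated variety}
$\VA(X)\subset\g^*$, the support of $\gr X$ for a good filtration. For a HC
module this is a finite union of nilpotent orbits in $\p^*=\kf^\perp$, see
\cite{KR,Vogan}. It meets every coadjoint orbit in an isotropic subvariety.
So HC modules are {\it holonomic} in the sense of Losev, \cite{Losev}.

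\subsection{Kobayashi's conjecture}
Let $\g'=\kf'\oplus\p'$ be a $\theta$-stable reductive subalgebra of $\g$,
and let $\pr:\g^*\rightarrow\g'^*$ be the restriction map. Suppose that a
simple HC $\g$-module $X$ contains a nonzero HC $\g'$-submodule $Y$. Then
$X$ is a union of such submodules, and one says that $X$ is
{\it discretely decomposable} over $\g'$. Kobayashi proved in
\cite[Section 3]{Kob98} that $\VA(Y)$ does not depend on $Y$ and that
$\pr\VA(X)\subset\VA(Y)$. He conjectured, \cite[Conjecture 5.11]{Kob11},
that
\begin{equation}\label{eq:conj}
\pr\VA(X)=\VA(Y).
\end{equation}

To our knowledge, (\ref{eq:conj}) has been established only for particular
families. These include the oscillator representation restricted to a dual
pair with a compact member, \cite{NOT}, the minimal representation of
$O(p,q)$, \cite{KO}, and the derived functor modules $A_{\q}(\lambda)$ for
symmetric pairs, \cite{Oshima}. For an exceptional pair see \cite{He}, and
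for a version with generalized Verma modules see \cite{Kob12}.

There are two difficulties in general. A good filtration on $X$ has no
obvious reason to induce a good filtration on $Y$, so $\VA(Y)$ could be
larger than the closure of $\pr\VA(X)$. Also, the map $\pr$ is usually not
proper on $\VA(X)$, so its image could fail to be closed.

\subsection{Main results}
Our first result is a stronger form of the conjecture.

\begin{Thm}\label{Thm:main}
Let $X$ be a $\g$-module with a locally finite action of $\kf$. Suppose that
$X$ is generated by a HC $\g'$-submodule $Y$. Then $\pr\VA(X)=\VA(Y)$.
\end{Thm}

A simple $\g$-module is generated by any nonzero subspace, so this proves
(\ref{eq:conj}). For an irreducible $(\g,K)$-module with disconnected $K$,
the assumption that $Y$ generates $X$ over $\g$ is needed even for
Kobayashi's inclusion. This is seen by restricting a discrete series of
$\operatorname{GL}_2(\mathbb R)$ to $\operatorname{SL}_2(\mathbb R)$.

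\begin{Cor}\label{Cor:main}
Let $X$ be a simple HC $\g$-module that is discretely decomposable over
$\g'$. Let $Y$ be a simple $\g'$-submodule or a simple $\g'$-quotient of $X$.
\begin{enumerate}
\item We have $\VA(Y)=\pr\VA(X)$. In particular, $\pr\VA(X)$ is closed and
equi-dimensional.
\item The Gelfand-Kirillov dimension of $Y$ equals
$\max_{x\in\VA(X)}\dim\ad^*(\p')x$.
\end{enumerate}
\end{Cor}

The proof also yields a criterion for discrete decomposability.

\begin{Thm}\label{Thm:crit}
Assume that $\g'$ is semisimple and is generated by $\p'$. Let $\z$ be its
centralizer in $\g$, and set $\m:=\kf'\oplus(\z\cap\kf)$. For a HC
$\g$-module $X$ the following conditions are equivalent.
\begin{enumerate}
\item $X$ is a union of HC $\g'$-submodules.
\item $\pr\VA(X)$ consists of nilpotent elements.
\item Every simple $\m$-module has finite multiplicity in $X$.
\end{enumerate}
\end{Thm}

The implication (1)$\Rightarrow$(2) is due to Kobayashi, \cite{Kob98}.
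Related criteria are studied in \cite{Kob98,Kob21,Kitagawa}. We include
Theorem \ref{Thm:crit} as a by-product and make no claim of priority for it.

\subsection{Leaves and slices}
Write $\g=\g'\oplus\q$ with a $\g'$-stable complement $\q$. We filter $U(\g)$
by giving $\g'$ weight $1$ and $\q$ weight $s\geqslant1$. This produces a
family of varieties $\VA_s$ attached to $X$. One end of the family sees
$\pr\VA(X)$ and the other sees $\VA(Y)$. The family can jump at certain
values of $s$. Such values are analogous to the slopes of a $D$-module,
\cite{Laurent,ACG}, and we have to show that there are none with $s>1$.

Our argument for this resembles the approach of \cite{Losev}. There an associated variety is
studied one symplectic leaf at a time: one splits off the symplectic factor
along a leaf and is left with a simpler question on the transverse slice.
We use a similar splitting, in classical form, for the contraction
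$\g'\ltimes\q$ of $\g$, which controls $\VA_s$ for $s>1$. Unlike the
varieties treated in \cite{Losev}, its dual usually has infinitely many
leaves. But its slices are described by centralizers in $\g'$, and on such
a slice the Jacobson-Morozov theorem rules out a jump. For the closedness
of $\pr\VA(X)$ we use the minimal vectors of Kempf and Ness, \cite{KN},
together with explicit vector fields along the fibers of $\pr$.

Section \ref{S_setting} contains reductions and a description of the
contraction. In Section \ref{S_slopes} we prove that $\VA(Y)$ is the closure
of $\pr\VA(X)$, and in Section \ref{S_closed} we prove that $\pr\VA(X)$ is
closed. The main results are deduced in Section \ref{S_proofs}.

\section{The setting}\label{S_setting}
\subsection{Reductions}\label{SS_red}
Let $X,Y$ be as in Theorem \ref{Thm:main}. Write $\g'=\g'_1\oplus\g'_2$, where
$\g'_1$ is the sum of the simple ideals not contained in $\kf$, and $\g'_2$ is
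the sum of the center and the remaining simple ideals. The algebra $\g'_2$
acts on $Y$ locally finitely. Choose a finite dimensional $\g'_2$-stable
subspace $Y_0$ generating $Y$. Then
$U_{\leqslant n}(\g')Y_0=U_{\leqslant n}(\g'_1)Y_0$. So $Y$ is a HC
$\g'_1$-module, with the same associated variety in $\g'^*_1\subset\g'^*$.
Also $\g'_2$ preserves the spaces $U_{\leqslant n}(\g)Y_0$, so $\VA(X)$
annihilates $\g'_2$. Therefore we may replace $\g'$ with $\g'_1$.

From now on we assume that {\it $\g'$ is semisimple and is generated by $\p'$}.

If $v_1,\ldots,v_r$ generate $Y$, then $\VA(Y)=\bigcup_i\VA(U(\g')v_i)$ and
$\VA(X)=\bigcup_i\VA(U(\g)v_i)$. So it is enough to prove Theorem
\ref{Thm:main} when
\begin{equation}\label{eq:cyclic}
\begin{gathered}
X=U(\g)v,\qquad Y=U(\g')v,\\
\dim U(\kf)v<\infty,\qquad \dim Z(\g')v<\infty.
\end{gathered}
\end{equation}

\subsection{A matrix realization}
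Choose a connected reductive group $G$ with Lie algebra $\g$ to which
$\theta$ lifts. Let $G',K,K'$ be the connected algebraic subgroups with Lie
algebras $\g',\kf,\kf'$. Take a maximal compact subgroup of
$G'\rtimes\langle\theta\rangle$ containing $\theta$, and enlarge it to a
maximal compact subgroup of $G\rtimes\langle\theta\rangle$. Embed
$G\rtimes\langle\theta\rangle$ into $\operatorname{GL}_N(\C)$ so that this
compact group consists of unitary matrices.

Then $\g,\g',\kf,\p$ are stable under the conjugate transpose $x\mapsto x^*$.
The form $(x,y):=\tr(xy)$ is nondegenerate on every $*$-stable subspace, and
$(\kf,\p)=0$. We use it to identify $\g^*$ with $\g$ and $\g'^*$ with $\g'$.
We set $\|x\|^2:=(x,x^*)$.

Let $\q$ be the orthogonal complement of $\g'$ in $\g$. Now $\pr$ is the
projection to $\g'$ along $\q$. It commutes with $\theta$, $*$ and $\ad\g'$.
We write
$$x':=\pr x,\qquad x'':=x-x'.$$

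For $x\in\p$ let $\cf_x$ be the centralizer of $x$ in $\g'$. This is a
$\theta$-stable algebraic subalgebra. Set $W_x:=\pr[\kf,x]\subset\p'$.

\begin{Lem}\label{Lem:W}
The orthogonal complement of $W_x$ in $\p'$ is $\cf_x\cap\p'$. Hence
$W_x=\p'\cap\cf_x^\perp$.
\end{Lem}
\begin{proof}
For $y\in\p'$ and $k\in\kf$ we have $(y,\pr[k,x])=(k,[x,y])$. Since
$[x,y]\in\kf$, this vanishes for all $k$ if and only if $[x,y]=0$. The second
claim follows because $\cf_x$ is $\theta$-stable.
\end{proof}

\subsection{The contraction}\label{SS_contr}
Let $\g_0:=\g'\ltimes\q$, where $\q$ is made into an abelian ideal. We denote
its bracket, and the resulting Poisson bracket on $S(\g)=\C[\g]$, by
$\{\cdot,\cdot\}$. The Hamiltonian flows of the elements of $\g'$ generate the
adjoint action of $G'$. The flow of $q\in\q$ is
\begin{equation}\label{eq:flow}
x\mapsto x+\tau\pr[x'',q],\qquad\tau\in\C.
\end{equation}

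These translations fix $x''$ and sweep out the annihilator in $\g'^*$ of the
centralizer $\cf$ of $x''$ in $\g'$. So the symplectic leaf through $x''$ is
$T^*(G'x'')$, and a transverse slice to it is
$\cf^*\times(\q/[\g',x''])$, compare with \cite{Rawnsley}. When $x''\in\p$, the
translations by $q\in\kf\cap\q$ sweep out $W_{x''}$, because
$\pr[\kf',x'']=0$.

\section{Weighted associated varieties}\label{S_slopes}
Throughout this section $X,Y,v$ are as in (\ref{eq:cyclic}), and
$J\subset U(\g)$ is the annihilator of $v$.

\subsection{Initial ideals}
The algebra $S(\g)$ is bigraded, with $S^i(\g')\otimes S^j(\q)$ in bidegree
$(i,j)$. Fix ordered bases of $\g'$ and $\q$. We identify $U(\g)$ with $S(\g)$
as a vector space by means of ordered monomials.

We use the following ways $\sigma$ of comparing bidegrees, with pairs ordered
lexicographically:
\begin{itemize}
\item $\sigma=s$, for real $s\geqslant1$: compare the weights $i+sj$;
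\item $\sigma=s+$, for $s\geqslant1$: compare the pairs $(i+sj,j)$;
\item $\sigma=s-$, for $s>1$: compare the pairs $(i+sj,-j)$;
\item $\sigma=\infty$: compare the pairs $(j,i)$.
\end{itemize}
For $0\neq u\in U(\g)$, let $\ini_\sigma u\in S(\g)$ be the sum of the
components of $u$ whose bidegrees are $\sigma$-maximal.

We have $[\g',\g']\subset\g'$ and $[\g',\q]\subset\q$. It follows that, for
every $\sigma$, the commutator of two basis vectors is strictly smaller than
their product. So $\ini_\sigma(u_1u_2)=\ini_\sigma(u_1)\ini_\sigma(u_2)$, and
the elements $\ini_\sigma u$ with $u\in J$ span an ideal
$I_\sigma\subset S(\g)$. Let $\VA_\sigma\subset\g$ be its zero set. Note that
$\VA_1=\VA(X)$. The ideals $I_{s\pm}$ and $I_\infty$ are bihomogeneous, and so
is $I_s$ for irrational $s$.

\begin{Lem}\label{Lem:ends}
We have $\VA_{1+}\cap\g'=\overline{\pr\VA(X)}$ and
$\VA_\infty\cap\g'=\VA(Y)$.
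\end{Lem}
\begin{proof}
If $I_\sigma$ is bihomogeneous, then $\VA_\sigma\cap\g'$ is the zero set of
$I_\sigma\cap S(\g')$. Now $\ini_{1+}u$ lies in $S(\g')$ if and only if
$\ini_1u$ does. So $I_{1+}\cap S(\g')=I_1\cap S(\g')$, and this ideal defines
$\overline{\pr\VA_1}$. Similarly, $\ini_\infty u$ lies in $S(\g')$ if and only
if $u\in U(\g')$. So $I_\infty\cap S(\g')=\gr(J\cap U(\g'))$, and this ideal
defines $\VA(Y)$.
\end{proof}

We say that a real number $t$ is {\it close to} $s+$, $s-$ or $\infty$ if it
lies in a sufficiently small interval $(s,s+\epsilon)$, in a sufficiently
small interval $(s-\epsilon,s)$, or is sufficiently large, respectively. Part
(1) of the next lemma is a standard fact about Gr\"obner fans, compare with
\cite{ACG} and \cite[Section 2.1]{SST}. We include a proof.

\begin{Lem}\label{Lem:fan}
\begin{enumerate}
\item Let $\sigma$ be $s+$, $s-$ or $\infty$. Then $I_t=I_\sigma$ for all $t$
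close to $\sigma$.
\item If $s>1$ and $\sqrt{I_s}$ is bihomogeneous, then
$\VA_{s+}=\VA_s=\VA_{s-}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let us prove (1). Choose $u_1,\ldots,u_r\in J$ such that the $\ini_\sigma u_l$
generate $I_\sigma$. For $t$ close to $\sigma$ we have
$\ini_tu_l=\ini_\sigma u_l$ for all $l$. Hence $I_\sigma\subset I_t$.

Let $E$ be a bihomogeneous complement to $I_\sigma$ in $S(\g)$, also viewed as
a subspace of $U(\g)$. Then $E\cap J=0$, since $\ini_\sigma u\in E$ for
$0\neq u\in E$. We claim that every $u\in U(\g)$ is congruent modulo $J$ to an
element of $E$ of no larger $t$-weight. Indeed, write $\ini_tu=e+f$ with
$e\in E$ and $f\in I_\sigma\subset I_t$ of the same $t$-weight as $u$.
Subtracting from $u$ the element $e$ and an element of $J$ with initial form
$f$ lowers the $t$-weight. The claim follows by induction.

Suppose that $I_t\neq I_\sigma$. Then $I_t\cap E$ contains a nonzero element
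$e$ that is homogeneous for the $t$-weight. Write $e=\ini_tu$ with $u\in J$.
By the claim, $u-e$ is congruent modulo $J$ to some $e_1\in E$ of smaller
$t$-weight than $e$. Then $0\neq e+e_1\in E\cap J$, a contradiction.

Let us prove (2). The ideal $I_{s\pm}$ is spanned by bihomogeneous components
of elements of $I_s$, so it lies in $\sqrt{I_s}$. Conversely, if
$f\in\sqrt{I_s}$ is bihomogeneous, then some power of $f$ is a bihomogeneous
element of $I_s$, and hence lies in $I_{s\pm}$.
\end{proof}

\subsection{Passing to a slice}
We now use the finiteness assumptions on $v$.

\begin{Lem}\label{Lem:nilp}
For every real $s\geqslant1$ and every $x\in\VA_s$, the element $x'$ is
nilpotent.
\end{Lem}
\begin{proof}
Let $f\in S(\g')^{G'}$ be homogeneous of positive degree, and let
$z\in Z(\g')$ have symbol $f$. There is a monic polynomial $P$ with
$P(z)\in J$. So $f^{\deg P}=\ini_sP(z)\in I_s$, and $f(x')=0$.
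\end{proof}

\begin{Lem}\label{Lem:slice}
Let $s>1$ be rational.
\begin{enumerate}
\item $\VA_s$ is contained in $\p$ and is $K'$-stable.
\item If $x\in\VA_s$, then $x+W_{x''}\subset\VA_s$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $U_{\leqslant a}\subset U(\g)$ be the span of the monomials of $s$-weight
at most $a$. After rescaling the index, this is a $\Z_{\geqslant0}$-filtration
with associated graded algebra $S(\g)$. The filtrations $U_{\leqslant a}v$ and
$F_a:=U_{\leqslant a}U(\kf)v$ on $X$ are both good. So $\VA_s$ is the support
of $\gr_FX$.

Let $k$ lie in $\kf'$ or in $\kf\cap\q$, and let $w\in\{1,s\}$ be its weight.
The derivation $\ad k$ maps $U_{\leqslant a}$ to $U_{\leqslant a+w-1}$. The
induced derivation of $S(\g)$ is $\{k,\cdot\}$, since $[\q,\q]$ has weight at
most $s$ and $s<2s-1$. As $k$ preserves $U(\kf)v$, we get
$kF_a\subset F_{a+w-1}$.

This has two consequences. First, $k\in S(\g)$ annihilates $\gr_FX$. These
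elements $k$ span $\kf$, so $\VA_s\subset\p$. Second, $k$ induces an operator
$\delta$ of degree $w-1$ on $\gr_FX$ such that
$$\delta(f\mu)=\{k,f\}\mu+f\delta(\mu),\qquad f\in S(\g),\ \mu\in\gr_FX.$$
So the annihilator of $\gr_FX$ is stable under the locally finite derivation
$\{k,\cdot\}$, and $\VA_s$ is stable under its flow. For $k\in\kf'$ this
completes the proof of (1). For $k\in\kf\cap\q$ it gives (2), by
(\ref{eq:flow}).
\end{proof}

\begin{Rem}
The subspace $\p$ meets every symplectic leaf of $\g_0^*$ in an isotropic
subvariety, since $\theta$ is an automorphism of $\g_0$. So (1) says, in
particular, that $\VA_s$ satisfies the holonomicity condition of \cite{Losev}.
Part (2) splits off the directions along the leaf through $x''$. It says that
the fiber of $\VA_s$ over $x''$ is the preimage of a subvariety in
$\p'/W_{x''}=(\cf_{x''}\cap\p')^*$, which is a part of the slice from Section
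\ref{SS_contr}. We show next that this subvariety is a cone.
\end{Rem}

\begin{Prop}\label{Prop:conical}
Let $s>1$ be rational and $x\in\VA_s$. Then $tx'+x''\in\VA_s$ for all
$t\in\C^\times$. Consequently, $\sqrt{I_s}$ is bihomogeneous.
\end{Prop}
\begin{proof}
Set $\cf:=\cf_{x''}$ and $W:=W_{x''}$.

{\it Step 1}. By Lemmas \ref{Lem:nilp} and \ref{Lem:slice}, every element of
$x'+W$ is nilpotent. So $(x'+w,x'+w)=0$ for all $w\in W$, and therefore
$(x',W)=0$. Lemma \ref{Lem:W} gives $x'\in\cf$.

{\it Step 2}. Let $\n\subset\cf$ be the Lie algebra of the unipotent radical of
the centralizer of $x''$ in $G'$. It is $\theta$-stable. It acts by zero on
the composition factors of the $\cf$-module $\C^N$, so $(\n,\cf)=0$. By Lemma
\ref{Lem:W}, we have $\n\cap\p'\subset W$.

{\it Step 3}. The image of $x'$ in the reductive algebra $\cf/\n$ is
nilpotent. By the Jacobson-Morozov theorem, there is $a\in\cf$ with
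$[a,x']-x'\in\n$. Replacing $a$ by its component in $\kf'$, we get
$$a\in\cf\cap\kf',\qquad[a,x']-x'\in\n\cap\p'.$$
The element $\exp(\tau a)\in K'$ fixes $x''$ and preserves $\n\cap\p'$. So it
maps $x$ into $e^\tau x'+x''+W$. By Lemma \ref{Lem:slice}, we conclude that
$e^\tau x'+x''\in\VA_s$.

Finally, $\VA_s$ is stable under the one-dimensional torus defined by the
$s$-weight. Together with the dilations of $x'$, this torus generates the
two-dimensional torus defined by the bigrading. So $\sqrt{I_s}$ is
bihomogeneous.
\end{proof}

\subsection{Absence of slopes}
\begin{Prop}\label{Prop:closure}
We have $\VA_{1+}=\VA_s=\VA_\infty$ for all real $s>1$. In particular,
$\VA(Y)=\overline{\pr\VA(X)}$.
\end{Prop}
\begin{proof}
The ideal $\sqrt{I_s}$ is bihomogeneous for every $s>1$. This is automatic for
irrational $s$ and follows from Proposition \ref{Prop:conical} for rational
$s$. By Lemma \ref{Lem:fan}, the function $s\mapsto\VA_s$ is locally constant
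on $(1,\infty)$, hence constant. By (1) of the same lemma, its value equals
both $\VA_{1+}$ and $\VA_\infty$. It remains to apply Lemma \ref{Lem:ends}.
\end{proof}

\subsection{A module with a slope}
Holonomicity of $X$ alone does not prevent a jump. Take $\g=\mathfrak{sl}_2$
with the standard basis $e,h,f$, and set $\g'=\C h$, $\q=\C e\oplus\C f$. The
definition of $\VA_s$ makes sense here as well. Let $J$ be the left ideal
generated by $e-1$ and the Casimir element $h^2+2h+4fe$. Then $X=U(\g)/J$ is
an infinite dimensional Whittaker module, and $h^2+2h+4f\in J$.

We see that $\VA_s$ is the line $e=h=0$ for $s<2$, the parabola
$e=h^2+4f=0$ for $s=2$, and the line $e=f=0$ for $s>2$. So $X$ is holonomic
and $\pr\VA(X)=\{0\}$, while $\VA(U(\g')v)=\g'^*$ for the generator $v$.

\section{Closedness of the projection}\label{S_closed}
In this section $V\subset\p$ is a closed $K$-stable cone such that $\pr V$
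consists of nilpotent elements. Our goal is the following statement.

\begin{Prop}\label{Prop:closed}
The set $\pr V$ is closed.
\end{Prop}

Let $\z$ be the centralizer of $\g'$ in $\g$, and let $x\mapsto x_\z$ be the
projection to $\z$ along $[\g',\g]$. This projection is $G'$-invariant. For
$x\in\p$ set
$$m(x):=\pr[x,x^*].$$
This is a Hermitian element of $\kf'$. We will use the identity
\begin{equation}\label{eq:moment}
([k,x],x^*)=(k,[x,x^*]),\qquad k\in\g.
\end{equation}

\subsection{Minimal vectors}
\begin{Lem}\label{Lem:commute}
We have $[x',x]=0$ for all $x\in V$.
\end{Lem}
\begin{proof}
The function $(x',x')$ vanishes on $V$. Differentiating along $k\in\kf$, we get
$0=(x',[k,x])=(k,[x,x'])$. Since $[x,x']\in\kf$, the claim follows.
\end{proof}

\begin{Lem}\label{Lem:minimal}
If $x\in V$ and $m(x)=0$, then $x\in\z$.
\end{Lem}
\begin{proof}
For $y\in\g'$, the adjoint of $\ad y$ with respect to the Hermitian form is
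$\ad y^*$. Using (\ref{eq:moment}), we get
$$\|[y,x]\|^2-\|[y^*,x]\|^2=([[y^*,y],x],x^*)=([y^*,y],m(x))=0.$$
So $\cf_x$ is $*$-stable, and hence $\cf_x\cap\cf_x^\perp=0$.

By Lemma \ref{Lem:commute}, we have $x'\in\cf_x$. Therefore $[(x')^*,x]=0$.
Applying $\pr$, we get $[(x')^*,x']=0$. A normal nilpotent matrix is zero, so
$x'=0$.

Now differentiate the identity of Lemma \ref{Lem:commute} at $x$ along
$k\in\kf$. Since $x'=0$, we get $[\pr[k,x],x]=0$. This means that
$W_x\subset\cf_x$. But $W_x\subset\cf_x^\perp$ by Lemma \ref{Lem:W}, so $W_x=0$.
By the same lemma, $\p'\subset\cf_x$. Since $\p'$ generates $\g'$, we get
$x\in\z$.
\end{proof}

\subsection{Vector fields along the fibers}
For $x,y\in\p$ set
$$k_y(x):=\pr[x,y]-[x',y]\in\kf,\qquad\xi_y(x):=[k_y(x),x].$$

\begin{Lem}\label{Lem:field}
For $x\in V$ and $y\in\p$ we have $\xi_y(x)'=0$ and $\xi_y(x)_\z=0$.
\end{Lem}
\begin{proof}
Set $\kappa:=\pr[x,y]$. By Lemma \ref{Lem:commute} and the Jacobi identity,
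$[[x',y],x]=[x',[y,x]]$. So
$$\xi_y(x)=[\kappa,x]+[x',[x,y]].$$
This element lies in $[\g',\g]$, and its image under $\pr$ is
$[\kappa,x']+[x',\kappa]=0$.
\end{proof}

\begin{Lem}\label{Lem:bound}
There is a constant $C$ with the following property. For every $x_0\in V$ there
is $x\in V$ such that $x'=x_0'$, $x_\z=(x_0)_\z$ and
$\|x\|\leqslant C(\|x'\|+\|x_\z\|)$.
\end{Lem}
\begin{proof}
{\it Step 1}. The set $F:=\{x\in V\mid x'=x_0',\ x_\z=(x_0)_\z\}$ is closed and
nonempty. Let $x\in F$ have minimal norm, and set $y:=x^*\in\p$.

For small real $\tau$, let $g(\tau)\in K$ be the solution of
$\dot g=k_y(\Ad(g)x)g$ with $g(0)=1$. The curve $x(\tau):=\Ad(g(\tau))x$ lies
in $V$ and has velocity $\xi_y(x(\tau))$. By Lemma \ref{Lem:field}, it lies in
$F$. So the derivative of $\|x(\tau)\|^2$ at $\tau=0$ vanishes. By
(\ref{eq:moment}), this says that $\operatorname{Re}(k_y(x),[x,x^*])=0$. Since
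$k_y(x)=m(x)-[x',x^*]$, we get
\begin{equation}\label{eq:upper}
\|m(x)\|^2=\operatorname{Re}([x',x^*],[x,x^*])\leqslant4\|x'\|\|x\|^3.
\end{equation}

{\it Step 2}. By Lemma \ref{Lem:minimal}, the function $\|m(u)\|^2+\|u_\z\|$
has no zeros on the compact set $\{u\in V\mid\|u\|=1\}$. Since $V$ is a cone,
there is $c>0$ such that
\begin{equation}\label{eq:lower}
\|m(u)\|^2+\|u_\z\|\|u\|^3\geqslant c\|u\|^4\qquad\text{for all }u\in V.
\end{equation}
Combining (\ref{eq:upper}) and (\ref{eq:lower}), we get
$c\|x\|\leqslant4\|x'\|+\|x_\z\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:closed}]
By \cite{KR}, there are finitely many nilpotent $K'$-orbits in $\p'$. So it is
enough to show that $\overline{K'x'}\subset\pr V$ for every $x\in V$. The
Zariski closure of an orbit coincides with its closure in the usual topology.
So any $a\in\overline{K'x'}$ has the form $a=\lim\Ad(k_n)x'$ with $k_n\in K'$.

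The points $\Ad(k_n)x\in V$ all have the same component in $\z$. By Lemma
\ref{Lem:bound}, there is a bounded sequence $x_n\in V$ with
$x_n'=\Ad(k_n)x'$. A limit point of this sequence lies in $V$ and projects
to $a$.
\end{proof}

\section{Proofs of the main results}\label{S_proofs}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
By Section \ref{SS_red}, we may assume (\ref{eq:cyclic}). Proposition
\ref{Prop:closure} gives $\VA(Y)=\overline{\pr\VA(X)}$. The variety $\VA(X)$ is
a closed $K$-stable cone in $\p$. Its projection consists of nilpotent
elements by Lemma \ref{Lem:nilp} with $s=1$. So $\pr\VA(X)$ is closed by
Proposition \ref{Prop:closed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:main}]
Let us prove (1). Every simple $\g'$-submodule $Y_1\subset X$ is HC, so
$\VA(Y_1)=\pr\VA(X)$ by Theorem \ref{Thm:main}. The associated variety of a
simple holonomic module is equi-dimensional by \cite[Theorem 1.2]{Losev}. For
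enveloping algebras this is a result of Gabber.

Now let $Y$ be a simple quotient of $X$. Since $X=U(\g)Y_1$, we get a nonzero
$\g'$-linear map $E\otimes Y_1\rightarrow Y$, where $E=U_{\leqslant n}(\g)$
with the adjoint action and $n\gg0$. So $Y$ is a quotient of $E\otimes Y_1$, and
$Y_1$ embeds into $E^*\otimes Y$. Tensoring with a nonzero finite dimensional
module does not change the associated variety. Hence $\VA(Y)=\VA(Y_1)$.

Let us prove (2). The variety $\VA(X)$ is a finite union of $K$-orbits. By
generic smoothness, $\dim\pr\VA(X)$ is the maximum, over $x\in\VA(X)$, of the
ranks of the maps
$$\kf\rightarrow\p'^*,\qquad k\mapsto\pr(\ad^*(k)x).$$
Up to sign, the transpose of this map is $y\mapsto\ad^*(y)x|_{\kf}$. Since
$\ad^*(\p')x$ annihilates $\p$, its rank is $\dim\ad^*(\p')x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:crit}]
Suppose that (1) holds. Then $X$ is generated by a HC $\g'$-submodule, and (2)
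follows from Theorem \ref{Thm:main}.

Suppose that (2) holds. Let $M\subset K$ be the connected reductive subgroup
with Lie algebra $\m$. Take $x\in\VA(X)$, and let $x_0$ be a point of minimal
norm in $\overline{K'x}$. By (\ref{eq:moment}) we have $m(x_0)=0$, so
$x_0\in\z\cap\p$ by Lemma \ref{Lem:minimal}. The element $x_0$ is nilpotent
because $X$ is HC. As in Step 3 of the proof of Proposition
\ref{Prop:conical}, there is $a\in\z\cap\kf$ with $[a,x_0]=x_0$. Hence
$0\in\overline{Mx}$.

Choose a finite dimensional $\kf$-stable subspace $X_0$ generating $X$, and
filter $X$ by the spaces $U_{\leqslant n}(\g)X_0$. Let $A$ be the quotient of
$S(\g)$ by the annihilator of $\gr X$. By the previous paragraph, every
homogeneous element of positive degree in $A^M$ is nilpotent. So
$\dim A^M<\infty$. Each $M$-isotypic component of $A$ is finitely generated
over $A^M$, hence is finite dimensional. Since $\gr X$ is a quotient of
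$A\otimes X_0$, we get (3).

Suppose that (3) holds. Then $X$ is a direct sum of finite dimensional
generalized eigenspaces for $Z(\m)$. The algebra $Z(\g')$ commutes with $\m$
and so preserves these spaces. Therefore $Z(\g')$ acts on $X$ locally
finitely, which gives (1).
\end{proof}

\end{document}
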